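\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\widehat{\mathbb C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{A rigidity theorem for circle packings and detour paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which infinite planar triangulations have a unique circle packing up to M\"obius transformations, with no restriction on the degrees or on the number of ends. Uniqueness holds if and only if almost every line can be replaced by ``detours'' through finitely many disks. This is in turn equivalent to a length--area inequality that involves only the combinatorics of the triangulation. We also prove the circle packing version of the implication ``removable implies rigid'' in the conjecture of He and Schramm.
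\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper is about the uniqueness of infinite circle packings. By the Koebe--Andreev--Thurston theorem, every finite simplicial triangulation of the sphere is the tangency pattern of a circle packing, and that packing is unique up to M\"obius transformations; see \cite{Ko,St}. For infinite triangulations existence persists, but uniqueness may fail.

\begin{definition}
A \textit{planar triangulation} is an infinite oriented simplicial complex $T$, with vertex set $V$, that is homeomorphic to a domain in $\Sph$. A \textit{circle packing} of $T$ is a family $P=(D_v)_{v\in V}$ of closed round disks in $\Sph$ with disjoint interiors such that:
\begin{enumerate}[(i)]
\item the disks of adjacent vertices are tangent, and
\item the three disks of each face enclose, with the orientation of that face, a curvilinear triangle containing no disk, called an \textit{interstice}.
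\end{enumerate}
The union $\Omega$ of the disks and interstices is the \textit{carrier} of $P$, and $E=\Sph\setminus\Omega$ is the \textit{singular set}. We call $T$ \textit{rigid} if any two of its packings differ by a M\"obius transformation.
\end{definition}

The carrier is a domain homeomorphic to $T$, and the components of $E$ correspond to the ends of $T$. Rodin and Sullivan \cite{RS} proved that the hexagonal triangulation is rigid. Schramm \cite{S91} proved that $T$ is rigid whenever it has a packing with a countable singular set. In the other direction, a triangulation that can be packed in a disk has many packings \cite{HS95}.

\begin{question}\label{Q1}
Which planar triangulations are rigid?
\end{question}

For triangulations with uncountably many ends, no necessary and sufficient condition seems to have been known. The corresponding question for conformal maps was settled by Ahlfors and Beurling \cite{AB}. They showed that every conformal embedding of a domain is M\"obius if and only if the complement is \textit{negligible for extremal distances} (NED). If $T$ has bounded degree, then two packings of $T$ are related by a quasiconformal map of their carriers, and the theory of such maps is available. For unbounded degree there is in general no such map.

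A second uniqueness problem arises if we restrict the competing packings. A \textit{circle domain} is a domain whose complementary components are round disks or points. He and Schramm \cite{HS93} proved that a triangulation with countably many ends has a unique packing whose carrier is a circle domain. In \cite{HS94} they showed that a circle domain with boundary of $\sigma$-finite length is conformally rigid, and they conjectured that rigidity of a circle domain is equivalent to conformal removability of its boundary. Rajala \cite{Ra} showed that rigidity does not imply removability. The other implication was proved by Ntalampekos \cite{N3} for boundaries that are \textit{countably} negligible for extremal distances (CNED), and in general in \cite{OA}. Very recently Ntalampekos \cite{N4} showed that the compact CNED sets in the plane are exactly the conformally removable ones. See \cite{NY} for a survey. These results concern conformal maps, and they leave the following question.

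\begin{question}\label{Q2}
If the carrier of a packing is a circle domain with conformally removable boundary, is the packing unique among those whose carriers are circle domains?
\end{question}

\subsection{Main result}
Our answer to Question \ref{Q1} rests on an idea that Ntalampekos \cite{N1} introduced in order to prove that the Sierpi\'nski gasket is removable for continuous $W^{1,p}$ functions, $p>2$. Almost every line through the gasket can be replaced by a \textit{detour path} that visits finitely many complementary components, all of which meet the line. The increments of a function along the line are then bounded by its oscillations on these components. After finitely many components are discarded, integration over parallel lines leaves only the tail of a convergent series. We show that the existence of such detours is exactly what makes a circle packing rigid.

A \textit{weight} is a function $a\colon V\to[0,\infty)$ with $\sum_u a(u)^2<\infty$. For distinct $v,w\in V$ we put
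\[
d_a(v,w)=\inf\sum_{i=1}^{k-1}a(u_i),
\]
where the infimum is over all finite paths $v=u_0,\dots,u_k=w$ in $T$. A packing is \textit{normalized} if $\infty$ is an interior point of an interstice. If a line $L$ meets $D_v$ and $D_w$, we let $\ell_a(L;v,w)$ be the sum of $a(u)$ over all $u\ne v,w$ such that $D_u$ meets the segment of $L$ between $D_v$ and $D_w$.

\begin{definition}\label{Def detour}
A normalized packing has the \textit{detour property} if for every weight $a$, almost every horizontal line and almost every vertical line $L$ satisfy
\begin{equation}\label{detour}
d_a(v,w)\le \ell_a(L;v,w)
\end{equation}
for all distinct $v,w$ whose disks meet $L$.
\end{definition}

In other words, a segment that crosses the singular set can be traded for a finite chain of tangent disks, at an arbitrarily small extra cost.

For distinct non-adjacent $v,w$, let $s_b(v,w)$ be the infimum of $\sum_{u\in\gamma}b(u)$ over all simple cycles $\gamma$ of $T$ that separate $v$ from $w$ in the surface $T$. Our Main Theorem is the following.

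\begin{theorem}\label{main}
For a planar triangulation $T$ the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $T$ is rigid.
\item Some normalized packing of $T$ has the detour property.
\item Every normalized packing of $T$ has the detour property.
\item For all distinct non-adjacent $v,w\in V$ and all weights $a,b$ we have
\begin{equation}\label{la}
d_a(v,w)\,s_b(v,w)\le\sum_{u\ne v,w}a(u)b(u).
\end{equation}
\end{enumerate}
If these hold, then the singular set has area zero.
\end{theorem}

Condition (iv) makes no reference to circles. For finite triangulations, inequalities of this kind always hold, and they underlie the square tilings of Schramm \cite{S93} and Cannon--Floyd--Parry \cite{CFP}. The theorem says that an infinite triangulation is rigid precisely when \eqref{la} survives.

The same method answers Question \ref{Q2}.

\begin{theorem}\label{removable}
Let $P$ be a packing of $T$ with carrier $\Omega$ and singular set $E$.
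\begin{enumerate}[\upshape(a)]
\item If $E$ is NED, then $T$ is rigid. If $T$ has bounded degree, the converse also holds.
\item If $\Omega$ is a circle domain and $\partial\Omega$ is conformally removable, then every packing of $T$ whose carrier is a circle domain is a M\"obius image of $P$.
\end{enumerate}
\end{theorem}

Proposition \ref{stokes}, on which the sufficiency of detours depends, follows the scheme of \cite{N1}. We combine it with a comparison of areas, in the tradition of the area method for circle domains \cite{Str}, which takes the place of the fixed point index of \cite{HS93}. For necessity we fill the holes of a finite piece of $T$ in a way adapted to a given weight. This is a discrete counterpart of the slit mappings in \cite{AB}. Theorem \ref{removable} also uses a perturbation theorem from \cite{N2}, and part (b) uses \cite{N4}. Theorem \ref{main} depends on neither.

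\subsection{Organization of the paper}
Section \ref{S notation} fixes notation. In Section \ref{S detour} we prove a Stokes formula for packings with the detour property, and in Section \ref{S area} we deduce rigidity from it. Section \ref{S fillings} shows that rigidity produces detours. The combinatorial condition is treated in Section \ref{S main}, which completes the proof of Theorem \ref{main}. Section \ref{S examples} contains the proof of Theorem \ref{removable} and some examples, and Section \ref{S remarks} collects final remarks.

\section{Notation and Terminology}\label{S notation}

We write $z=x+iy$, and $L_y$ for the horizontal line at height $y$. The area of a set $A$ is $|A|$, and the length of an interval $I$ is $|I|$. For a disk $D$, the concentric disk with $\lambda$ times its radius is $\lambda D$. The letter $C$ denotes constants.

Let $P$ be a normalized packing. The interstice containing $\infty$ is the \textit{outer interstice} $\Delta_0$, and $K$ is the closure of $\Sph\setminus\Delta_0$. The disks and the other closed interstices are the \textit{cells} of $P$. They lie in the compact set $K\subset\C$, so the radii $r_u$ satisfy
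\begin{equation}\label{radii}
\pi\sum_u r_u^2\le |K|.
\end{equation}
A compact subset of $\Omega$ meets finitely many cells. A line is \textit{generic} if it is tangent to no circle under consideration and contains no point of tangency.

We fix finite connected sets $V_1\subset V_2\subset\cdots$ with union $V$, where $V_1$ contains the three vertices of $\Delta_0$. We let $Z_n$ be the finite family consisting of the disks $D_u$, $u\in V_n$, and the bounded interstices that border on one of them.

Joining the centers of tangent disks by segments draws $T$ in the plane. A cycle becomes a Jordan polygon contained in the union of its disks. It separates $v$ from $w$ if and only if this polygon separates $D_v$ from $D_w$.

A bounded interstice lies in the convex hull of its corners. Its diameter is therefore at most four times the middle one of its three radii, and it is contained in $5D$ whenever $D$ is one of the two largest disks bounding it. A generic segment that crosses an interstice enters and leaves through different disks.

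\begin{lemma}\label{chain}
If a curve in the carrier joins $D_v$ to $D_w$, then some path from $v$ to $w$ consists of vertices whose disks meet the curve. This also holds for packings of finite triangulations of the sphere, whose carrier is $\Sph$.
\end{lemma}

\begin{proof}
The curve meets finitely many cells. It can pass from one disk to another only through a point of tangency or an interstice, and any two sides of an interstice are adjacent.
\end{proof}

We will use Bojarski's inequality \cite{Bo}: if $D_i$ are disks with disjoint interiors and radii $r_i$, and if $c_i\ge0$ and $\lambda\ge 1$, then
\begin{equation}\label{boj}
\int\Bigl(\sum_i\frac{c_i}{r_i}\chi_{\lambda D_i}\Bigr)^2\le C(\lambda)\sum_i c_i^2 .
\end{equation}

\section{Detour packings}\label{S detour}

\begin{prop}\label{stokes}
Let $P$ have the detour property. Let $g\colon\bigcup_u\partial D_u\to\C$ be continuous, and suppose that $a(u)=\diam g(\partial D_u)$ is a weight. Then
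\[
\oint_{\partial K}g\,dy=\lim_{n\to\infty}\sum_{A\in Z_n}\oint_{\partial A}g\,dy,
\]
and the same holds with $dx$ in place of $dy$.
\end{prop}

\begin{proof}
If $A$ is $K$ or a cell, then $\oint_{\partial A}g\,dy$ is the integral over $y$ of $\sum(g(q)-g(p))$, where the sum is over the components $(p,q)$ of the intersection of $L_y$ with the interior of $A$. Call the components of $L_y\cap K\setminus\bigcup Z_n$ the \textit{gaps} of $L_y$. A generic line has finitely many gaps, and
\begin{equation}\label{gaps}
\oint_{\partial K}g\,dy-\sum_{A\in Z_n}\oint_{\partial A}g\,dy=\int\sum_{\text{gaps }(p,q)}(g(q)-g(p))\,dy .
\end{equation}

At an end of a gap the line passes between a cell in $Z_n$ and a cell outside $Z_n$. One of the two is a disk and the other is an interstice. Every bounded interstice bordering on a disk of $Z_n$ belongs to $Z_n$, so the cell on the side of the gap is the disk. Thus a gap $(p,q)$ begins with a chord of some $D_v$ and ends with a chord of some $D_w$.

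Suppose that $v\ne w$. Consecutive circles along a path in $T$ share a point, so by \eqref{detour}
\[
|g(q)-g(p)|\le a(v)+d_a(v,w)+a(w)\le\sum_{D_u\cap(p,q)\ne\emptyset}a(u)
\]
for almost every $y$. The resulting bound is trivially true if $v=w$. A disk $D_u$ meets at most one gap, and it meets none if $u\in V_n$. Hence the absolute value of \eqref{gaps} is at most
\[
\int\sum_{\substack{u\notin V_n\\ D_u\cap L_y\ne\emptyset}}a(u)\,dy=2\sum_{u\notin V_n}a(u)r_u .
\]
By \eqref{radii} and the Cauchy--Schwarz inequality, this is the tail of a convergent series. For $dx$ we use vertical lines.
\end{proof}

\section{Area estimates}\label{S area}

Let $P$ be a normalized packing of $T$ and let $P'$ be any other packing of $T$. After applying a M\"obius transformation to $P'$, we may assume that it has the same outer interstice $\Delta_0$ and the same three disks around it. Each cell $A$ of $P$ has a \textit{partner} $A'$ in $P'$.

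As in \cite{RS}, we map each interstice of $P$ onto its partner by the M\"obius transformation that matches the corners. These maps agree at points of tangency, so together they define a continuous map $f$ with $f(\partial D_u)=\partial D_u'$. On $\Delta_0$ it is the identity. With $\nu$ denoting the outer unit normal, set
\[
\Phi(A)=\oint_{\partial A}\langle f,\nu\rangle\,ds=\oint_{\partial A}(\re f\,dy-\im f\,dx).
\]
In particular, $\Phi(K)=2|K|$.

\begin{lemma}\label{flux}
If $A$ is a bounded interstice, then
\[
\Phi(A)=|A|+|A'|-\int_A|f'-1|^2.
\]
If $A,A'$ are closed disks and $f\colon\partial A\to A'$ is any measurable map, then $\Phi(A)\le|A|+|A'|$.
\end{lemma}

\begin{proof}
In the first case $f$ is holomorphic and injective near $A$. Thus $\Phi(A)=2\int_A\re f'$ by the divergence theorem, and $|A'|=\int_A|f'|^2$. In the second case let $r,r'$ be the radii and let $z'$ be the center of $A'$. Then
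\[
\Phi(A)=\oint_{\partial A}\langle f-z',\nu\rangle\,ds\le2\pi rr'\le\pi r^2+\pi r'^2. \qedhere
\]
\end{proof}

\begin{prop}\label{sufficiency}
If $P$ has the detour property, then $T$ is rigid and $|E|=0$.
\end{prop}

\begin{proof}
By \eqref{radii} for $P'$, Proposition \ref{stokes} applies to $f$. It gives
\begin{equation}\label{total}
\lim_{n\to\infty}\sum_{A\in Z_n}\Phi(A)=2|K|.
\end{equation}
The areas of the cells of $P$ add up to $|K|-|E|$, and those of $P'$ add up to at most $|K|$. By Lemma \ref{flux},
\[
2|K|\le 2|K|-|E|-\sum_{\Delta}\int_\Delta|f'-1|^2,
\]
where $\Delta$ runs over the bounded interstices. Hence $|E|=0$, and $f$ is a translation on each interstice. The interstices of two faces with a common edge share a corner, so all of these translations coincide with the identity on $\Delta_0$. Every circle is a union of sides of interstices, and therefore $P'=P$.
\end{proof}

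\section{Fillings}\label{S fillings}

Let $T_n$ be the union of the closed faces of $T$ that have a vertex in $V_n$. Any two faces of $T_n$ are joined by a sequence of faces of $T_n$ in which consecutive ones share an edge. So the graph of $T_n$ is $2$-connected, and each component of the complement of $T_n$ in the sphere is bounded by a simple cycle. We call these components \textit{holes}. A \textit{filling} of $T_n$ is a finite simplicial triangulation of the sphere obtained by triangulating the holes.

The next lemma is the usual compactness argument behind the ring lemma of \cite{RS}. It shows in particular that $T$ has a packing, since fillings exist by Lemma \ref{fill}.

\begin{lemma}\label{compact}
For each $n$ let $P_n$ be a packing of a filling of $T_n$, and suppose that all $P_n$ have the same outer interstice $\Delta_0$. Then a subsequence of $P_n$ converges, disk by disk, to a packing of $T$.
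\end{lemma}

\begin{proof}
Pass to a subsequence along which each disk converges to a disk or to a point. Call the vertex \textit{degenerate} in the latter case. Let $u$ be a non-degenerate vertex with two non-degenerate neighbors. If $u$ has a degenerate neighbor, take a maximal run of such neighbors in the cyclic order around $u$. It is flanked by distinct non-degenerate neighbors $u',u''$. The whole run shrinks to one point, which lies in the limit disks of $u,u',u''$. But three disks with disjoint interiors have no common point. So all neighbors of $u$ are non-degenerate.

Starting from the outer face, we find that no vertex is degenerate. The conditions defining a packing now pass to the limit.
\end{proof}

An \textit{interval system} on a graph assigns a compact interval $I_u\subset\R$, possibly a point, to each vertex, in such a way that the intervals of adjacent vertices intersect. The main observation is that an interval system can be extended over a hole almost for free.

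\begin{lemma}\label{fill}
Suppose that an interval system is given on a cycle $u_1,\dots,u_k$, and let $\varepsilon>0$. Then the cycle bounds a simplicial triangulation of a disk, with no further edges between the $u_i$, to which the system extends so that $\sum|I_u|^2<\varepsilon$, the sum being over the new vertices.
\end{lemma}

\begin{proof}
We first build a collar. Choose $t_i\in I_{u_i}\cap I_{u_{i+1}}$, with indices modulo $k$. Add a vertex $v_i$, with interval $\{t_i\}$, that forms a face with $u_i$ and $u_{i+1}$. Join $v_{i-1}$ to $v_i$ by a path with $N$ new interior vertices, all adjacent to $u_i$. Their intervals are the $N$ consecutive equal parts of the interval from $t_{i-1}$ to $t_i$, which lies in $I_{u_i}$. The new vertices form a cycle, and they contribute at most $N^{-1}\sum_i|I_{u_i}|^2$. This is less than $\varepsilon$ for large $N$.

We triangulate the new cycle by diagonals. As long as it has more than three vertices, choose a vertex whose interval has the smallest right endpoint $t$. The intervals of both its neighbors contain $t$. So we may join these neighbors by an edge and continue with the shorter cycle.
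\end{proof}

\begin{prop}\label{necessity}
If $T$ is rigid, then every normalized packing $P$ of $T$ has the detour property.
\end{prop}

\begin{proof}
Fix a weight $a$ and distinct vertices $v,w$. Put
\begin{equation}\label{system}
I_v=\{0\},\qquad I_u=[d_a(v,u),\,d_a(v,u)+a(u)]\quad\text{for }u\ne v.
\end{equation}
This is an interval system on $T$, and $\dist(I_v,I_w)=d_a(v,w)$.

By Lemma \ref{fill}, its restriction to $T_n$ extends to a filling of $T_n$ whose new vertices satisfy $\sum|I_u|^2<1/n$. Let $P_n=(D_u^n)$ be the packing of this filling with the same outer interstice as $P$. By Lemma \ref{compact} and rigidity, $D_u^n\to D_u$ for every $u\in V$.

Let $L_y$ meet the interiors of $D_v$ and $D_w$. For large $n$ it meets $D^n_v$ and $D^n_w$, and we let $\sigma_n$ be its segment between them. The packing $P_n$ has no singular set. Applying Lemma \ref{chain} to $\sigma_n$, we get
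\[
d_a(v,w)\le\sum_{\substack{u\ne v,w\\ D_u^n\cap\sigma_n\ne\emptyset}}|I_u|.
\]
Fix $m$. As $n\to\infty$, the upper limit of the sum of the terms with $u\in V_m$ is at most $\ell_a(L_y;v,w)$. The sum of the other terms is at most
\[
h_{n,m}(y)=\sum_{\substack{u\notin V_m\\ D^n_u\cap L_y\ne\emptyset}}|I_u|,
\]
where $u$ runs over the vertices of the filling. All disks of $P_n$ lie in $K$, so the Cauchy--Schwarz inequality gives
\[
\int h_{n,m}(y)\,dy\le C|K|^{1/2}\Bigl(\frac1n+\sum_{u\in V\setminus V_m}a(u)^2\Bigr)^{1/2}.
\]
By Fatou's lemma, the integral of $(d_a(v,w)-\ell_a(L_y;v,w))^+$ over the heights under consideration is at most $C|K|^{1/2}(\sum_{u\in V\setminus V_m}a(u)^2)^{1/2}$. Letting $m\to\infty$, we obtain \eqref{detour} for almost every $y$. There are countably many pairs $v,w$, and vertical lines are handled in the same way.
\end{proof}

\section{Main Theorem}\label{S main}

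It remains to compare the detour property with \eqref{la}.

\begin{prop}\label{la to detour}
If $T$ satisfies condition \textup{(iv)} of Theorem \ref{main}, then every normalized packing of $T$ has the detour property.
\end{prop}

\begin{proof}
Suppose that \eqref{detour} fails for some $a,v,w$ and all lines $L_y$ with $y$ in a set $Y$ of measure $\mu>0$. Then $v,w$ are not adjacent, since $d_a(v,w)>0$. Let $\sigma_y$ be the segment of $L_y$ between $D_v$ and $D_w$, and let $b(u)$ be the measure of $\{y\in Y:D_u\cap\sigma_y\ne\emptyset\}$. As $b(u)\le2r_u$, this is a weight.

The polygon of a cycle separating $v$ from $w$ meets every $\sigma_y$, and it lies in the disks of that cycle. Hence $s_b(v,w)\ge\mu$. On the other hand,
\[
\sum_{u\ne v,w}a(u)b(u)=\int_Y\ell_a(L_y;v,w)\,dy<\mu\,d_a(v,w).
\]
This contradicts \eqref{la}. The case of vertical lines is the same.
\end{proof}

\begin{prop}\label{detour to la}
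If a normalized packing $P$ of $T$ has the detour property, then $T$ satisfies condition \textup{(iv)} of Theorem \ref{main}.
\end{prop}

\begin{proof}
Put $\alpha=d_a(v,w)$ and $\beta=s_b(v,w)$; we may assume that both are positive. Let $X$ be the closed annulus obtained by removing the interiors of $D_v$ and $D_w$ from $\Sph$, and let
\[
M=[0,\alpha]\times(\R/\beta\Z).
\]
We will construct a map from $X$ onto $M$ whose image has area at most $\sum_{u\ne v,w} a(u)b(u)$, up to an arbitrarily small error.

\smallskip\noindent\textit{Step 1: Rectangles.}
For $u\ne v,w$ let $I_u$ be the image of the interval in \eqref{system} under $t\mapsto\min(t,\alpha)$. It contains $0$ if $u$ is adjacent to $v$, and it contains $\alpha$ if $u$ is adjacent to $w$.

Lift the graph $T\setminus\{v,w\}$ to the infinite cyclic cover of $X$, with deck transformation $\tau$. The lifted graph is connected, because the neighbors of $v$ and those of $w$ form cycles that go once around $X$. The \textit{cost} of a walk is the sum of $b$ over its vertices, omitting the first. A walk from $\tilde u$ to $\tau^k\tilde u$ projects to a closed walk, which splits into simple cycles and doubled edges. At least $|k|$ of these cycles separate $v$ from $w$, so the cost is at least $|k|\beta$.

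Fix a lifted vertex $\tilde u_0$. Let $\varphi(\tilde u)$ be the infimum of $k\beta$ plus the cost of a walk from $\tau^k\tilde u_0$ to $\tilde u$, taken over all $k\in\Z$ and all such walks. By the last paragraph $\varphi$ is finite. Moreover $\varphi(\tau\tilde u)=\varphi(\tilde u)+\beta$, and the intervals $J_{\tilde u}=[\varphi(\tilde u)-b(u),\varphi(\tilde u)]$ form an interval system.

Assign to $\tilde u$ the rectangle $I_u\times J_{\tilde u}$. Assign to $v$ and $w$ the lines $\{0\}\times\R$ and $\{\alpha\}\times\R$. Pairwise intersecting intervals have a common point, so the three sets assigned to a lifted face have a common point. Let $R_u\subset M$ be the projection of the set assigned to $u$. Then $|R_u|\le a(u)b(u)$ for $u\ne v,w$.

\smallskip\noindent\textit{Step 2: A map on the carrier.}
We make the following choices in the cover, equivariantly. For each edge $e$ and each face $\Delta$, choose points $p_e$ and $p_\Delta$ common to the sets assigned to their vertices. Send the point of tangency of $e$ to $p_e$. Send the side of the interstice $\Delta$ between the points of tangency of $e$ and $e'$ to the broken line $p_e,p_\Delta,p_{e'}$. Extend the map over $\Delta$ with values in the tripod formed by the three segments $[p_\Delta,p_e]$. Extend it over each disk with values in the corresponding rectangle.

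This defines a continuous map $F\colon X\cap\Omega\to M$ with the following properties:
\begin{itemize}
\item $F(D_u)\subset R_u$ for $u\ne v,w$;
\item if $u,u'$ are any two vertices of a face $\Delta$, then $F(\Delta)\subset R_u\cup R_{u'}$;
\item $F$ maps the two boundary circles of $X$ to the two boundary circles of $M$, with degree one.
\end{itemize}
In particular, the image of $F$ lies in $\bigcup_{u\ne v,w}R_u$.

\smallskip\noindent\textit{Step 3: Extension over the singular set.}
Define a weight $c$ by $c(v)=c(w)=\beta$ and $c=a+b$ elsewhere. Then $\diam R_u\le c(u)$ for all $u$, and so
\begin{equation}\label{rect}
\dist(R_u,R_{u'})\le d_c(u,u').
\end{equation}
Fix a large $n$ with $v,w\in V_n$, and set
\[
\eta=\sum_{u\notin V_n}c(u)^2,\qquad\rho=\sum_{u\notin V_n}\frac{c(u)}{r_u}\chi_{6D_u}.
\]
Take a square grid $\mathcal G$ whose mesh $\delta$ is so small that the squares meeting $E$ are disjoint from $\Delta_0$ and from all cells of $Z_n$. We call these squares \textit{singular}.

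We have $|E|=0$ by Proposition \ref{sufficiency}. So for almost every translate of the grid, its vertices lie in $\Omega$, and its lines are generic and satisfy \eqref{detour} for the weight $c$. Averaging over translates and using \eqref{boj}, we can also arrange that
\begin{equation}\label{grid}
\delta\int_{\mathcal G}\rho^2\,ds\le C\eta .
\end{equation}

For a singular square $Q$, let $N_Q$ be the set of vertices $u$ such that $D_u$ either meets $\partial Q$ or is one of the two largest disks around an interstice containing a corner of $Q$. Then $N_Q\cap V_n=\emptyset$, and $5D_u$ meets $\partial Q$ for each $u\in N_Q$. Put $\omega_Q=\sum_{u\in N_Q}c(u)$.

Let $G=F$ off the singular squares, and also on those sides of singular squares that lie in $\Omega$. If such a side $e$ belongs to $Q$, then $F(e)$ is connected and is covered by the sets $R_u$, $u\in N_Q$. On a side $e$ that meets $E$, let $G$ run along a shortest path in $M$ between the values of $F$ at the two endpoints. Each of these values lies within $\omega_Q$ of the set $R_u$ of the first disk that $e$ meets when traversed from that endpoint. By \eqref{detour} and \eqref{rect}, the sets $R_u$ of any two disks meeting $e$ lie within $\omega_Q$ of each other.

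It follows that $G(\partial Q)$ and all the sets $R_u$, $u\in N_Q$, lie in a ball $B_Q\subset M$ of radius $C\omega_Q$.

We now estimate these balls. Let $\sigma_Q$ be the part of the sum $\omega_Q$ that comes from disks with $r_u\le\delta$. If $5D_u$ meets a side $e$ and $r_u\le\delta$, then $6D_u$ contains a piece of length $r_u$ of the segment $3e$, which has the same midpoint as $e$ and three times its length. Thus $\sigma_Q\le\sum_{e\subset\partial Q}\int_{3e}\rho\,ds$. By the Cauchy--Schwarz inequality and \eqref{grid},
\[
\sum_Q\sigma_Q^2\le C\eta .
\]
The number of $u\in N_Q$ with $r_u>\delta$ is bounded by an absolute constant, because the disks have disjoint interiors. So either $\omega_Q\le C\sigma_Q$, or $\omega_Q\le Cc(u)$ for some $u\in N_Q$. In the second case $B_Q$ lies in the $Cc(u)$-neighborhood of $R_u$. In both cases $\omega_Q\le C\sqrt\eta$, and
\[
\Bigl|\bigcup_QB_Q\Bigr|\le C\sum_Q\sigma_Q^2+C\sum_{u\notin V_n}c(u)^2\le C\eta.
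\]
If $n$ is large, the balls $B_Q$ are contractible, and we extend $G$ over each $Q$ with values in $B_Q$.

\smallskip\noindent\textit{Step 4: Conclusion.}
The map $G\colon X\to M$ is continuous and agrees with $F$ on $\partial X$. It is onto, since the two boundary circles of $M$ are not homotopic in the complement of an interior point. Therefore
\[
\alpha\beta=|M|\le\sum_{u\ne v,w}a(u)b(u)+C\eta .
\]
Letting $n\to\infty$ gives \eqref{la}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{sufficiency} shows that (ii) implies (i) and that $|E|=0$. Proposition \ref{necessity} shows that (i) implies (iii). Since $T$ has a packing, (iii) implies (ii). Finally, (ii) implies (iv) by Proposition \ref{detour to la}, and (iv) implies (iii) by Proposition \ref{la to detour}.
\end{proof}

\section{Removable sets and Examples}\label{S examples}

\subsection{Removable sets}
A compact set $S\subset\C$ is NED, respectively CNED, if the conformal modulus of the family of curves joining any two disjoint continua is unchanged when we keep only the curves that avoid $S$ apart from their endpoints, respectively meet $S$ in a countable set. We quote two results of Ntalampekos.

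\begin{theorem}[{\cite[Theorems 1.3 and 4.1]{N2}}]\label{perturb}
Let $S$ be a compact NED (respectively CNED) set, and let $\rho\ge0$ be a Borel function in $L^2(\C)$. Outside a family of modulus zero, every rectifiable path $\gamma$ with distinct endpoints has the following property. For each $\varepsilon>0$ there is a path $\widetilde\gamma$ with the same endpoints, lying in the $\varepsilon$-neighborhood of $\gamma$, such that
\[
\int_{\widetilde\gamma}\rho\,ds\le\int_\gamma\rho\,ds+\varepsilon,
\]
and such that $\widetilde\gamma$ avoids $S$ apart from its endpoints (respectively, meets $S$ in a countable set).
\end{theorem}

\begin{theorem}[\cite{N4}]\label{cned}
A compact subset of the plane is conformally removable if and only if it is CNED.
\end{theorem}

In view of Theorem \ref{cned}, the next proposition contains part (b) of Theorem \ref{removable} and the first half of part (a).

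\begin{prop}
Let $P,P'$ be normalized packings of $T$ with the same outer interstice. Suppose that either
\begin{enumerate}[\upshape(a)]
\item $E$ is NED, or
\item the carriers $\Omega,\Omega'$ are circle domains and $\partial\Omega$ is CNED.
\end{enumerate}
Then $P=P'$.
\end{prop}

\begin{proof}
Extend the map $f$ of Section \ref{S area} over the disks, to a homeomorphism $\Omega\to\Omega'$. Complementary components correspond to ends, so $f$ induces a bijection $\kappa\mapsto\kappa'$ between the components of $E$ and those of $E'$.

In case (b) we declare the countably many components $\kappa$ for which $\kappa$ or $\kappa'$ is a disk to be cells as well, with partners $\kappa'$. We add the first $n$ of them to $Z_n$. In both cases, a \textit{round cell} is a cell that is not an interstice. For a round cell $A$ let $r(A)\ge0$ be its radius and let $a(A)=\diam A'$. Both quantities are square summable.

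It is enough to define $f$ on the boundaries of the new cells, with values in their partners, so that \eqref{total} holds. Lemma \ref{flux} and the proof of Proposition \ref{sufficiency} then give $P=P'$.

\smallskip\noindent\textit{Step 1: Estimate along a detour.}
Define a set-valued map $\Psi$ as follows. If $z$ lies in a disk of $P$, then $\Psi(z)$ is the union of the partners of the disks containing $z$. If $z$ lies in a component $\kappa$ of $E$, then $\Psi(z)=\kappa'$. If $z$ is an interior point of an interstice, then $\Psi(z)=\{f(z)\}$. Call $z$ \textit{regular} if it is not of this last type.

On the closed set of regular points $\Psi$ is upper semicontinuous, and its values are continua. Its values at any two boundary points of an interstice intersect. Hence, for a path $\gamma$ with regular endpoints $p,q$, the union of $\Psi(z)$ over the regular points $z$ of $\gamma$ is a continuum.

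Suppose that $\gamma\subset\Omega$ in case (a), or that $\gamma\cap\partial\Omega$ is countable in case (b). Then this continuum is covered by countably many points together with the partners of the round cells that meet $\gamma$. Projecting to a line, we get
\begin{equation}\label{along}
\diam(\Psi(p)\cup\Psi(q))\le\sum_{A\text{ round},\ A\cap\gamma\ne\emptyset}a(A).
\end{equation}

\smallskip\noindent\textit{Step 2: Estimate along a line.}
The non-constant paths that meet a given countable set form a family of modulus zero. So we can choose a Borel function $\rho_n^*\ge0$, supported in a fixed bounded set, with $\|\rho_n^*\|_{L^2}\le1/n$, whose integral is infinite along every non-constant rectifiable path through a cell that is a point. Put
\[
\rho_n=\rho_n^*+\sum\frac{a(A)}{r(A)}\chi_{2A},
\]
the sum being over the round cells $A\notin Z_n$ with $r(A)>0$. By \eqref{boj}, $\rho_n\in L^2$. For a subset $\sigma$ of a line define
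\[
e_n(\sigma)=\int_\sigma\rho_n\,ds+\sum_{\substack{A\notin Z_n\text{ round}\\ A\cap\sigma\ne\emptyset}}a(A).
\]
As in Proposition \ref{stokes},
\begin{equation}\label{tail}
\int e_n(L_y)\,dy\le\frac Cn+C\sum_{A\notin Z_n\text{ round}}a(A)r(A)\longrightarrow0,
\end{equation}
and likewise for vertical lines.

For almost every horizontal or vertical line $L$ and all $n$, we have $e_n(L)<\infty$, and Theorem \ref{perturb} applies to $\rho_n$ and every segment of $L$. Let $[p,q]\subset L$ be disjoint from the round cells of $Z_n$ and have regular endpoints; in case (a) assume also that $p,q\in\Omega$. We claim that
\begin{equation}\label{segment}
\diam(\Psi(p)\cup\Psi(q))\le e_n([p,q]).
\end{equation}

Let $\widetilde\gamma$ be the path given by Theorem \ref{perturb} for $\gamma=[p,q]$. If $\varepsilon$ is small, it avoids the round cells of $Z_n$. It avoids the cells that are points, since its $\rho_n$-length is finite. If it meets a round cell $A$ and is not contained in $2A$, then $A$ contributes at least $a(A)$ to its $\rho_n$-length. If $\widetilde\gamma\subset2A$, then $r(A)\ge|p-q|/4$. There are finitely many cells this large, and for small $\varepsilon$ those that meet $\widetilde\gamma$ also meet $[p,q]$. Now \eqref{segment} follows from \eqref{along} as $\varepsilon\to0$.

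\smallskip\noindent\textit{Step 3: Boundary values.}
This step is needed only in case (b). Let $\kappa\in Z_n$ be a disk among the new cells. Let $p$ be an endpoint of $L\cap\kappa$, where $L$ is a horizontal line as in Step 2. If $z,z'\in L\setminus\kappa$ tend to $p$, then $e_n([z,z'])\to0$, because every other cell is at positive distance from $p$. The partners of interstices near $p$ have small diameters. So by \eqref{segment}, the sets $\Psi(z)$ shrink to a point $f_1(p)\in\kappa'$ as $z\to p$ along $L\setminus\kappa$. This defines a measurable function $f_1$ almost everywhere on $\partial\kappa$. Vertical lines define $f_2$ in the same way.

We check that $f_1=f_2$ almost everywhere. By the theorems of Egorov and Lusin, $\partial\kappa$ is covered up to a null set by compact sets $H$ on which both limits are uniform and $f_2$ is continuous. Almost every $p\in H$ is a limit of points $p'\in H$ from both sides. If $p'$ is on the appropriate side, then the outward horizontal ray from $p$ meets the outward vertical ray from $p'$ at a point $z$, and $z\to p$ as $p'\to p$. The set $\Psi(z)$ is close to both $f_1(p)$ and $f_2(p')$. Hence $f_1(p)=f_2(p)$, and we take this common value as $f(p)$.

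\smallskip\noindent\textit{Step 4: Integration.}
Formula \eqref{gaps} holds for $f$ and the present family $Z_n$. An endpoint $p$ of a gap lies either on the circle of a disk $D_u$ with $u\notin V_n$, where $f(p)\in\Psi(p)$, or on one of the new cells of $Z_n$. Applying \eqref{segment}, and passing to the limit in the second case, we find that a gap $(p,q)$ satisfies $|f(q)-f(p)|\le e_n((p,q))$. Each round cell meets at most one gap. So the integrand in \eqref{gaps} is at most $e_n(L_y)$ in absolute value. Now \eqref{tail} and its vertical version give \eqref{total}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{removable}]
Let $T$ be rigid and of bounded degree, and let $P$ be normalized. Suppose that $E$ is not NED. By the theorem of Ahlfors and Beurling \cite{AB}, there is then a bounded injective holomorphic function $g$ on $\Omega$.

By the ring lemma \cite{RS}, adjacent disks have comparable radii, and there is $\lambda>1$ such that $\lambda D_u\subset\Omega$ for all but finitely many $u$. For these $u$, Koebe's distortion theorem gives $(\diam g(D_u))^2\le C|g(D_u)|$. Thus $\diam g(\partial D_u)$ is a weight. By \eqref{radii}, the same is true for the functions $z^jg(z)$, $j\ge0$.

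The packing $P$ has the detour property by Theorem \ref{main}. Proposition \ref{stokes} and Cauchy's theorem now yield
\[
\oint_{\partial K}z^jg(z)\,dz=0\qquad\text{for all }j\ge0 .
\]
So the Laurent series of $g$ at $\infty$ is constant, a contradiction.
\end{proof}

\subsection{Examples}
In the following examples the degrees are arbitrary, and there may be uncountably many ends.

\begin{corollary}
A planar triangulation $T$ is rigid in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item The singular set of some normalized packing projects to null sets on both coordinate axes.
\item Some weight has an infinite sum along every infinite simple path. By \cite{HS95} this holds if the simple random walk on $T$ is recurrent.
\item There is $N$ such that for every $n$ one can find finitely many disjoint cycles of length at most $N$, disjoint from $V_n$, that separate $V_n$ from all ends of $T$.
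\end{enumerate}
\end{corollary}

\begin{proof}
In case (i) almost every horizontal or vertical line lies in the carrier, and \eqref{detour} follows from Lemma \ref{chain}.

In case (ii) let $b$ be the given weight and take any normalized packing. The sum of $b$ over the disks meeting $L_y$ has integral $2\sum b(u)r_u<\infty$, so it is finite for almost every $y$. If a line meets $E$, then the disks that it meets before it first reaches $E$ span an infinite connected subgraph, which contains an infinite simple path. So almost every horizontal line misses $E$. The same holds for vertical lines, and (i) applies.

In case (iii) let $\gamma_j$ be the cycles and let $H_j$ be the closed bounded regions enclosed by their polygons. These regions cover $E$, and $\diam H_j\le2\sum_{u\in\gamma_j}r_u$. Let $v,w\in V_n$. We reroute the part of a segment inside $H_j$ along $\gamma_j$, and apply Lemma \ref{chain} to the rest. This gives
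\[
d_a(v,w)\le\ell_a(L_y;v,w)+\sum_{j:\,H_j\cap L_y\ne\emptyset}\ \sum_{u\in\gamma_j}a(u).
\]
The integral of the last term over $y$ is at most $N\sum_{u\notin V_n}(a(u)^2+r_u^2)$, which tends to $0$. Thus \eqref{detour} holds for almost every horizontal line, and similarly for vertical lines.
\end{proof}

\section{Concluding Remarks}\label{S remarks}

Rigidity is equivalent to the convergence of finite packings regardless of boundary conditions. Indeed, if $T$ is rigid, then by Lemma \ref{compact} the normalized packings of arbitrary fillings of $T_n$ converge to the packing of $T$. Conversely, this convergence is the only consequence of rigidity used in the proof of Proposition \ref{necessity}.

Two points are left open. First, our proof that rigidity forces the singular set to be NED uses the bound on the degrees, and we do not claim this implication without it. Second, Ahlfors and Beurling \cite{AB} also characterize NED sets as those for which every conformal image of the complementary domain has a complement of area zero. Theorem \ref{main} gives one half of the discrete analogue of this statement.

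\begin{question}
Does every non-rigid planar triangulation have a circle packing whose singular set has positive area?
\end{question}

\end{document}
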